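\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Critical coupling in high dimensions]{The critical coupling of the almost Mathieu operator in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ge and You proved Anderson localization for the almost Mathieu operator on $\Z^d$, at all Diophantine frequencies and phases, above a threshold coupling. We determine how this threshold grows with $d$: outside a set of frequencies of measure $o(1)$, it is $d^{2+o(1)}$. Most states are already localized at coupling $d^{1+o(1)}$. Between the two scales, localized states coexist with continuous spectrum. The proof rests on an arithmetic condition for almost reducibility whose constants do not depend on the number of frequencies.
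\end{abstract}

\maketitle

\section{Introduction}
We study the operators
\begin{equation}\label{L}
(L_{V,\alpha,\theta}u)_n=\sum_{k\in\Z^d}\hat V_ku_{n-k}+2\cos2\pi(\theta+n\cdot\alpha)u_n,\qquad u\in\ell^2(\Z^d),
\end{equation}
with $V$ real analytic on $\T^d$, frequency $\alpha\in\T^d$ and phase $\theta\in\T$. The Aubry dual of \eqref{L} is
\begin{equation}\label{H}
(H_{V,\alpha,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad u\in\ell^2(\Z).
\end{equation}
The main example is $V_\lambda(x)=2\lambda^{-1}\sum_{j=1}^d\cos2\pi x_j$. It gives the almost Mathieu operator on $\Z^d$,
\begin{equation}\label{AMO}
\cH_{\lambda,\alpha,\theta}=\lambda L_{V_\lambda,\alpha,\theta}=\Delta+2\lambda\cos2\pi(\theta+n\cdot\alpha)\delta_{nn'} .
\end{equation}

\emph{Anderson localization} (AL) means pure point spectrum with exponentially decaying eigenfunctions. For $d=1$ and Diophantine $\alpha$, Jitomirskaya \cite{J} proved that \eqref{AMO} has a single transition, at $\lambda=1$. Above it, AL holds for every phase in the set $\Theta$ of Diophantine phases.\footnote{$\alpha$ is Diophantine if $\|n\cdot\alpha\|_\T\ge\gamma|n|^{-\tau}$ for some $\gamma,\tau>0$ and all $n\neq0$. We write $\theta\in\Theta=\Theta(\alpha)$ if $\|2\theta-n\cdot\alpha\|_\T\ge\gamma(1+|n|)^{-\tau}$ for some $\gamma,\tau>0$ and all $n$.} Bourgain and Jitomirskaya \cite{BJ} treated \eqref{L} for $d=1$ and small $V$. Ge and Jitomirskaya \cite{GJ} have recently treated all analytic one-frequency potentials in the regime of positive Lyapunov exponent.

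For $d>1$, localization at large coupling was first obtained for positive measure sets of frequencies \cite{CD,B07,JLS}. The duality method of \cite{AYZ,JK} allows a fixed Diophantine frequency and almost every phase. Ge and You \cite{GY} reached every $\theta\in\Theta$. Cao, Shi and Zhang \cite{CSZ} have since treated general analytic potentials at a fixed Diophantine frequency.

These higher dimensional results do not say where localization ends. Their thresholds depend on $d$ and on Diophantine constants, and we know of no published bound that is polynomial in $d$. Some dependence on $\alpha$ is unavoidable: for $d=2$, Bourgain \cite{B02} found sets of frequencies of small positive measure for which \eqref{H} has point spectrum at small coupling. Two questions remain for typical $\alpha$. What replaces the value $\lambda=1$? Is there still a single transition?

We answer both in high dimensions. Below, $o(1)$ refers to $d\to\infty$ with $\delta$ fixed, and is uniform in $\lambda$.

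\begin{Theorem}\label{main}
Let $0<\delta<\frac12$. Each of the following holds for $\alpha$ outside a subset of $\T^d$ of measure $o(1)$.
\begin{enumerate}
\item $\cH_{\lambda,\alpha,\theta}$ has Anderson localization for all $\lambda\ge d^{2+\delta}$ and all $\theta\in\Theta$.
\item There is a set $\Theta_\alpha\subset\T$ of measure $1-o(1)$ such that, for all $\lambda\ge d^{1+\delta}$ and $\theta\in\Theta_\alpha$, $\cH_{\lambda,\alpha,\theta}$ has an eigenfunction with
\[u_0=1,\qquad \sum_{n\ne0}|u_n|e^{|n|}=o(1).\]
\item If $d^{1+\delta}\le\lambda\le d^{2-\delta}$, there is an open interval in which the spectrum of $\cH_{\lambda,\alpha,\theta}$ is non-empty and purely continuous for every $\theta$. Here the exceptional set may depend on $\lambda$.
\end{enumerate}
\end{Theorem}

Define the critical coupling by
\[\lambda_c(\alpha)=\inf\{\lambda_0>0:\ \cH_{\lambda,\alpha,\theta}\text{ has AL for all }\lambda>\lambda_0,\ \theta\in\Theta\}.\]
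Parts (1) and (3) give its order of growth.

\begin{Corollary}
For every $\delta>0$, $d^{2-\delta}\le\lambda_c(\alpha)\le d^{2+\delta}$ outside a set of measure $o(1)$.
\end{Corollary}

For almost every $\theta$, the set of $n$ with $\theta+n\cdot\alpha\in\Theta_\alpha$ has density $|\Theta_\alpha|$, by the ergodic theorem. Parts (2) and (3) therefore show that the one-dimensional transition splits.

\begin{Corollary}
Let $d^{1+\delta}\le\lambda\le d^{2-\delta}$. For $\alpha$ outside a set of measure $o(1)$ and almost every $\theta$, a fraction $1-o(1)$ of the sites carry an exponentially decaying eigenfunction concentrated at that site. The same operator has non-trivial continuous spectrum.
\end{Corollary}

\begin{Remark}
For independent uniformly distributed potentials, the whole spectrum is localized once $\lambda\ge Cd\log d$ \cite{AM,Sch}, in agreement with Anderson's count of resonances \cite{A}. For \eqref{AMO} that count gives the right power of $d$ for most states, but the wrong one for complete localization.
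\end{Remark}

The exponent $1$ is optimal in the following sense. Let $\mathcal E_{\lambda,\alpha}$ be the set of $E$ such that $\lambda E$ is an eigenvalue of $\cH_{\lambda,\alpha,\theta}$ for some $\theta$.

\begin{Proposition}\label{one}
There are absolute constants $c,C>0$ such that $\mathcal E_{\lambda,\alpha}$ has outer measure at most $C\lambda/d$ for every rationally independent $\alpha$. For $\lambda\ge d^{1+\delta}$ and $\alpha$ outside a set of measure $o(1)$, its outer measure is at least $c$.
\end{Proposition}

Part (1) is a case of a dimension-free form of Eliasson's theorem \cite{E} and of the theorem of Ge and You. The sets $\Sigma_{\alpha,V}$ and $\mathcal{AR}$ are defined in Section 2.

\begin{Theorem}\label{general}
Let $0<p<\frac12$. There is $C_p$, independent of $d$, with the following property. For every even sequence $v_k\ge0$ on $\Z^d$ there is a set of frequencies of measure at most
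\[C_p\sum_{k\in\Z^d}\big(v_ke^{2|k|}\big)^p\]
outside which, for all real $V$ with $|\hat V_k|\le v_k$, we have $\Sigma_{\alpha,V}=\mathcal{AR}$ and $L_{V,\alpha,\theta}$ has AL for all $\theta\in\Theta$.
\end{Theorem}

\begin{Remark}
By Theorem \ref{main}(3), this statement is false for every $p>\frac12$.
\end{Remark}

\begin{Remark}
Our results are asymptotic in $d$. They do not locate a transition in a fixed dimension, and they leave open the non-perturbative question of whether a zero Lyapunov exponent for \eqref{H} implies localization for \eqref{L}. We do not prove that the continuous spectrum in (3) is absolutely continuous. For $\lambda\ll d$ we bound the Lebesgue measure of the eigenvalues, not their spectral weight.
\end{Remark}

We now describe the proof. A standard KAM step gives up analyticity on all Fourier modes in order to pay for the few resonant ones. We instead bound the perturbation coefficient by coefficient with a majorant, and enlarge the majorant at the resonant vectors. When the scale shrinks by a factor $R$, we enlarge it by about $R^2$ if all energies are to be treated, and by about $R$ if only a typical energy is. A given vector stays resonant with probability about $1/R$. So the expected $\ell^p$ mass of the majorant is multiplied by about $R^{2p-1}$ or $R^{p-1}$. This is the origin of the exponents $2$ and $1$.

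The removal of non-resonant modes is due to Hou and You \cite{HY}, and the rotation at a resonance to Moser--P\"oschel \cite{MP} and Eliasson \cite{E}. Fixed weights adapted to the Fourier support appear in P\"oschel \cite{P} and, for cocycles, in Wang--You \cite{WY}. Our weights change at every scale according to the resonances of $\alpha$.

For $\lambda\ll d^2$ there are many pairs of frequencies closer than $1/\lambda$. One such pair reduces the cocycle to a Dirac system whose mass changes sign slowly, and each sign change carries a zero mode, as in \cite{JR}. A second pair modulates the energies of these modes. We show that the Lyapunov exponent is then positive by complexifying the second pair, in the spirit of Herman \cite{He} and Sorets--Spencer \cite{SS}.

\section{Preliminaries}
We write $e(t)=e^{2\pi it}$, $|k|=\sum|k_j|$ and $\|t\|_\T=\operatorname{dist}(t,\Z)$. Set
\[
D_\rho=\begin{pmatrix}e(\rho)&0\\0&e(-\rho)\end{pmatrix},\quad
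\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\mathsf n=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
The Lie algebra $su(1,1)$ consists of the matrices $\left(\begin{smallmatrix}it&z\\\bar z&-it\end{smallmatrix}\right)$ with $t$ real. For $0<\rho<\frac12$ let
\begin{gather*}
P_\rho=\frac1{\sqrt{2\sin2\pi\rho}}\begin{pmatrix}e(\rho)&e(-\rho)\\1&1\end{pmatrix},\\
J_\rho=P_\rho^{-1}\mathsf nP_\rho=\frac1{2\sin2\pi\rho}\begin{pmatrix}i&ie(-2\rho)\\-ie(2\rho)&-i\end{pmatrix}.
\end{gather*}
We identify $SL(2,\R)$ with $SU(1,1)$ by conjugating with $P_{1/4}$. The rotation by $2\pi\rho$ becomes $D_\rho$, and $P_\rho P_{1/4}^{-1}\in SL(2,\R)$. Frequencies are always rationally independent, that is, $k\cdot\alpha\notin\Z$ for $k\ne0$.

\subsection{Quasi-periodic cocycles}
A map $B$ conjugates the cocycle $(\alpha,A)$ to $B(x+\alpha)^{-1}A(x)B(x)$. The Schr\"odinger cocycle is
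\[S_E^V(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.\]
We have
\begin{equation}\label{basic}
S_E^{V+W}=S_E^V(I+W\mathsf n)=S_E^Ve^{W\mathsf n},\qquad P_\rho^{-1}S^0_{2\cos2\pi\rho}P_\rho=D_\rho .
\end{equation}
Let $L(E)$ be its Lyapunov exponent and $\rho(E)\in[0,\frac12]$ its rotation number. The spectrum $\Sigma_{\alpha,V}$ of \eqref{H} is the set of $E$ for which $(\alpha,S_E^V)$ is not uniformly hyperbolic. We write $E\in\mathcal{AR}$ if $E\in\Sigma_{\alpha,V}$ and there are analytic $PSL(2,\R)$-valued conjugacies along which the cocycle converges to a constant, uniformly on a fixed complex neighborhood of $\T^d$.

We use two standard facts. For $w\in\R^d$, the Lyapunov exponent of $(\alpha,S_E^V(\cdot+iyw))$ is convex in $y$. The rotation number is invariant under conjugacies homotopic to a constant, and for small $su(1,1)$-valued $F$,
\begin{equation}\label{rot}
\|\rho(\alpha,D_\rho e^F)-\rho\|_\T\le C\|F\|_\infty .
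\end{equation}

\subsection{The integrated density of states}
The integrated density of states equals $1-2\rho(E)$ and is continuous. Comparison with $V=0$ gives
\begin{equation}\label{ids}
|E-2\cos2\pi\rho(E)|\le\|V\|_\infty\qquad\text{if }0<\rho(E)<\tfrac12 .
\end{equation}
Let $G_x(z)=\langle\delta_0,(H_{V,\alpha,x}-z)^{-1}\delta_0\rangle$. By Kotani theory \cite{K,S}, for almost every $x$ the boundary value $G_x(E+i0)$ is purely imaginary and non-zero at almost every $E$ with $L(E)=0$.

\subsection{Aubry duality}
The spectrum of $L_{V,\alpha,\theta}$ is $\Sigma_{\alpha,V}$ for every $\theta$. If $B$ is analytic and conjugates $S_E^V$ to $D_\theta$, then
\[(E-V(x))B_{11}(x)=e(\theta)B_{11}(x+\alpha)+e(-\theta)B_{11}(x-\alpha).\]
So the Fourier coefficients of $B_{11}$ form an eigenfunction of $L_{V,\alpha,\theta}$. In the other direction we have the following well-known fact.

\begin{Lemma}\label{noeig}
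If $E$ is an eigenvalue of $L_{V,\alpha,\theta}$, then $L(E)=0$.
\end{Lemma}
\begin{proof}
Let $\psi\in L^2(\T^d)$ have the eigenfunction as its sequence of Fourier coefficients. For almost every $x$, $\phi_n=e(n\theta)\psi(x+n\alpha)$ solves $H_{V,\alpha,x}\phi=E\phi$, and $\frac1N\sum_{n=1}^N|\phi_n|^2\to\|\psi\|_2^2\in(0,\infty)$. If $L(E)>0$, Oseledets' theorem forces $\phi$ to grow or decay exponentially, a contradiction.
\end{proof}

\begin{Theorem}[Ge--You {\cite[Theorem 1.1]{GY}}]\label{geyou}
Let $\alpha$ be Diophantine, $V\in C^\omega(\T^d,\R)$ and $\Sigma_{\alpha,V}=\mathcal{AR}$. Then $L_{V,\alpha,\theta}$ has AL for all $\theta\in\Theta$.
\end{Theorem}

\section{Chains of majorants}
In this section we introduce our arithmetic condition and estimate how often it holds. The absolute constants $K$ (large) and $\eta_*$ (small) are fixed in Section 4.

\begin{Definition}
A \emph{majorant} on $\Z^D$ is an even function $M:\Z^D\to[0,\infty)$ with
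\[M(0)\ge1,\qquad M*M\le3M,\qquad \sum_kM(k)e^{|k|}\le2 .\]
\end{Definition}

\begin{Definition}
Let $a\in\{1,2\}$. A \emph{chain of order $a$} for $\omega\in\T^D$ consists of scales $\eta_*\ge\eta_0>\eta_1>\cdots$ tending to $0$ and majorants $M_0,M_1,\dots$ such that, with $\beta_n=K\eta_n/\eta_{n+1}$,
\begin{equation}\label{chain}
M_{n+1}(q)\ge\beta_n^a\,M_n(q)\qquad\text{whenever }q\ne0\text{ and }\|q\cdot\omega\|_\T\le2\eta_n .
\end{equation}
\end{Definition}

\begin{Proposition}\label{typical}
Let $a\in\{1,2\}$ and $0<p<1/a$. There are scales $\eta_n$, depending only on $a$ and $p$, with the following property. For every $D$ and every even $\Xi:\Z^D\to[0,\infty)$, all $\omega$ outside a set of measure at most $6\sum_k(\Xi(k)e^{2|k|})^p$ have a chain of order $a$ with these scales and with $M_0\ge\Xi$.
\end{Proposition}

\begin{proof}
Let $h_n=1+\frac1{n+1}$ and $[X]_n=\sum_k(X(k)e^{h_n|k|})^p$. Since $p\le1$, this quantity is subadditive, and it is submultiplicative under convolution.

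We first turn a small function into a majorant. Let $X\ge0$ be even with $[X]_n\le\frac14$. Starting from $0$, the iterates of the map $Z\mapsto X+Z*Z$ increase and satisfy $[Z]_n\le2[X]_n$. Their limit $X^\circ$ therefore obeys
\begin{equation}\label{closure}
X^\circ=X+X^\circ*X^\circ,\qquad [X^\circ]_n\le2[X]_n .
\end{equation}
Hence $(\delta_0+X^\circ)*(\delta_0+X^\circ)\le\delta_0+3X^\circ$ and $\sum X^\circ(k)e^{|k|}\le[X^\circ]_n^{1/p}\le\frac12$. So $\delta_0+X^\circ$ is a majorant.

Fix $A$ with $A(1-ap)\ge4$, and let $n_0=n_0(a,p)$ be large. Put $m_n=n+n_0$, $\eta_{-1}=1$ and $\eta_n=\eta_{n-1}m_n^{-A}$. Partition $\T^D$ into dyadic cubes of side $l_n\in(\frac12\eta_nm_n^{-3},\eta_nm_n^{-3}]$, and put $l_{-1}=1$. These partitions are nested and generate a filtration $\mathcal F_n$.

Call $q\ne0$ \emph{flagged at step $n$} if either $|q|>m_n^3$, or $\|q\cdot\omega'\|_\T\le2\eta_n$ for some $\omega'$ in the cube of side $l_n$ containing $\omega$. Set $\Xi_0=\Xi$. As long as $[\Xi_n]_n\le\frac14$, define
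\[M_n=\delta_0+\Xi_n^\circ,\qquad \Xi_{n+1}(q)=\beta_n^aM_n(q)\,\mathbf 1\{q\ne0\text{ is flagged at step }n\}.\]
If $[\Xi_n]_n>\frac14$, stop and set all later $\Xi$'s to zero. Then $\Xi_n$ is $\mathcal F_{n-1}$-measurable. If we never stop, $(\eta_n,M_n)$ is the required chain.

A flagged $q$ with $|q|\le m_n^3$ satisfies $\|q\cdot\omega\|_\T\le3\eta_n$. Varying one coordinate $\omega_j$ with $q_j\neq0$ shows that this event has conditional probability at most
\[18\eta_n/l_{n-1}\le36m_n^{3-A}\]
given $\mathcal F_{n-1}$. For $|q|>m_n^3$ we have instead $e^{-p(h_n-h_{n+1})|q|}\le e^{-pm_n}$. Since $\beta_n=K(m_n+1)^A$, for $n_0$ large and all $n$,
\[\beta_n^{ap}\max\{36m_n^{3-A},e^{-pm_n}\}\le\tfrac18 .\]
By \eqref{closure},
\[\mathbb E\big([\Xi_{n+1}]_{n+1}\,\big|\,\mathcal F_{n-1}\big)\le\tfrac14[\Xi_n]_n .\]
By Markov's inequality, the probability that we ever stop is at most $\sum_{n\ge0}4\cdot4^{-n}[\Xi]_0\le6[\Xi]_0$.
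\end{proof}

\section{Anderson localization with dimension-free constants}
We prove two deterministic statements. Their constants do not depend on $d$.

\begin{Theorem}\label{allE}
Suppose that $\alpha$ has a chain $(\eta_n,M_n)$ of order $2$. There is $\kappa_*=\kappa_*(\eta_0)>0$ such that $\Sigma_{\alpha,V}=\mathcal{AR}$ for every real $V$ with $|\hat V_k|\le\kappa_*M_0(k)$.
\end{Theorem}

\begin{Theorem}\label{oneE}
Let $0<\gamma\le\theta\le\frac12-\gamma$, and suppose that $(\alpha,-2\theta)\in\T^{d+1}$ has a chain $(\eta_n,\mathbf M_n)$ of order $1$. Let $V$ be real with $|\hat V_k|\le\kappa\,\mathbf M_0(k,m)$ for $m=0,1$, where $\kappa\le\kappa_*(\eta_0,\gamma)$. If $\rho(E)=\theta$, then $S_E^V$ is conjugate to $D_\theta$ by a map
\[B=P_\theta(I+B'),\qquad\sum_k\|\hat B'_k\|e^{|k|}\le C(\eta_0,\gamma)\,\kappa .\]
\end{Theorem}

We first derive the localization results from them.

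\begin{proof}[Proof of Theorem \ref{general} and Theorem \ref{main}(1)]
Apply Proposition \ref{typical} with $a=2$ and $\Xi=v/\kappa_*$. Then apply Theorems \ref{allE} and \ref{geyou}, recalling that almost every $\alpha$ is Diophantine. This proves Theorem \ref{general}. For Theorem \ref{main}(1), take $v_k=d^{-2-\delta}$ for $|k|=1$ and $v_k=0$ otherwise, and choose $\frac1{2+\delta}<p<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\kappa=d^{-\delta/2}$ and $\frac1{1+\delta/2}<p<1$. Apply Proposition \ref{typical} with $a=1$ and $D=d+1$, taking $\Xi(k,m)=d^{-1-\delta}/\kappa$ for $|k|=1$, $|m|\le1$, and $\Xi=0$ otherwise. Fix $\gamma>0$. We obtain the following.
\begin{itemize}
\item[($*$)] For $(\alpha,\theta)\in\T^d\times[\gamma,\frac12-\gamma]$ outside a set of measure $O(d^{1-p(1+\delta/2)})=o(1)$, Theorem \ref{oneE} applies to $V_\lambda$ with $\kappa=d^{-\delta/2}$, for all $\lambda\ge d^{1+\delta}$.
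\end{itemize}
After normalization, the Fourier coefficients of $B_{11}$ give an eigenfunction with $u_0=1$ and $\sum_{n\ne0}|u_n|e^{|n|}\le C_{\gamma,\delta}\,\kappa$. The reflection $n\mapsto-n$ handles the phase $-\theta$. Now use Fubini's theorem and let $\gamma\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
By Lemma \ref{noeig}, $\mathcal E_{\lambda,\alpha}\subset\mathcal Z=\{E:L(E)=0\}$. Write
\[1/G_x(z)=V_\lambda(x)-z-m_x(z),\]
where $m_x$ is the sum of the two half-line Weyl functions. It is the Borel transform of a measure of mass $2$. For almost every $x$, Kotani theory gives $\operatorname{Re}m_x(E+i0)=V_\lambda(x)-E$ almost everywhere on $\mathcal Z$. Choose such an $x$ with $V_\lambda(x)>d/\lambda$. The weak $L^1$ inequality for Borel transforms gives $|\mathcal Z\cap(-\infty,0]|\le C\lambda/d$. An $x$ with $V_\lambda(x)<-d/\lambda$ handles $[0,\infty)$.

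For the lower bound use ($*$) with $\gamma=\frac18$. For $\alpha$ outside a set of measure $o(1)$, the good phases have measure at least $\frac18$. Let $E$ correspond to one of them. Then $E\in\mathcal E_{\lambda,\alpha}$, and $B$ conjugates $S^{V_\lambda}_{E'}$ to $D_\theta\exp((E-E')B^{-1}\mathsf nB)$. By \eqref{rot}, $|\rho(E')-\rho(E)|\le C|E'-E|$ with an absolute $C$, once $d$ is large. So a Lipschitz map sends these energies onto a set of measure at least $\frac18$.
\end{proof}

\subsection{Matrix majorants}
Write $\check N(k)=N(-k)$. A majorant $M$ on $\Z^d$ and a function $N\ge0$ form a \emph{pair} if
\begin{equation}\label{pair}
N*M\le3N,\qquad N*\check N\le3M .
\end{equation}
For example, $(M,M)$ is a pair. Summing the second inequality gives $\sum N\le\sqrt6$. For a matrix function $F$, let $\|F\|_{M,N}$ be the least $r$ such that
\[|\hat F_{11}|,\ |\hat F_{22}|\le rM,\qquad|\hat F_{12}|\le rN,\qquad|\hat F_{21}|\le r\check N .\]
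This is a complete norm, with $\|FF'\|\le6\|F\|\|F'\|$ and $\|F\|_\infty\le C\|F\|$. In particular, if $X$ and $G$ have norm below an absolute constant, then
\begin{equation}\label{exp}
\begin{aligned}
e^{X+G}&=e^Xe^{G_1},& \|G_1\|&\le2\|G\|,\\
e^Xe^G&=e^{G_2},& \|G_2\|&\le2(\|X\|+\|G\|).
\end{aligned}
\end{equation}

An $su(1,1)$-valued function $F=\left(\begin{smallmatrix}i\phi&f\\\bar f&-i\phi\end{smallmatrix}\right)$ is called \emph{$(\rho,\eta)$-resonant} if $\hat\phi$ is supported in $\{q:\|q\cdot\alpha\|_\T\le\eta\}$ and $\hat f$ is supported in
\[\cK=\{k:\|k\cdot\alpha-2\rho\|_\T\le\eta\}.\]
The next two lemmas are proved in the Appendix.

\begin{Lemma}\label{elim}
There is an absolute $c_0>0$ with the following property. Let $\eta\le1$, and let $F$ be $su(1,1)$-valued with $\|F\|_{M,N}\le r\le c_0\eta$. Then there is an $su(1,1)$-valued $Y$ with $\|Y\|_{M,N}\le r/\eta$ such that $e^Y$ conjugates $D_\rho e^F$ to $D_\rho e^{F'}$, where $F'$ is $(\rho,\eta)$-resonant and $\|F'\|_{M,N}\le2r$.
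\end{Lemma}

\begin{Lemma}\label{boost}
Let $X=\left(\begin{smallmatrix}it&z\\\bar z&-it\end{smallmatrix}\right)$ and $s>0$. There is $P\in SU(1,1)$ with $\|P\|^2\le3(1+|z|/s)$ such that the entries $t',z'$ of $P^{-1}XP$ satisfy $|t'|,|z'|\le|t|+|z|$, and either $|z'|\le s$, or $t'=0$ and $|z'|>s$.
\end{Lemma}

\subsection{Proof of Theorem \ref{allE}}
The following lemma is one step of the iteration.

\begin{Lemma}\label{step}
Let $\eta'<\eta\le\eta_*$ and $\beta=K\eta/\eta'$. Let $(M,N)$ be a pair, and let $M'$ be a majorant with $M'(q)\ge\beta^2M(q)$ whenever $q\ne0$ and $\|q\cdot\alpha\|_\T\le2\eta$. Suppose that $F$ is $su(1,1)$-valued, that $\|F\|_{M,N}\le r\le c_0\eta$, and that $(\alpha,D_\rho e^F)$ is not uniformly hyperbolic. Then this cocycle is conjugate to $(\alpha,D_{\rho'}e^{F^+})$, where $(M',N')$ is a pair for some $N'$ and
\[\|F^+\|_{M',N'}\le r':=\frac{r\eta'}{2\eta}=\frac{Kr}{2\beta}.\]
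\end{Lemma}

\begin{proof}
Apply Lemma \ref{elim}, and let $\phi,f$ be the entries of $F'$. Put $N_\cK=N\mathbf 1_\cK$ and $\varsigma=\sum N_\cK$. Any difference $q$ of two elements of $\cK$ satisfies $\|q\cdot\alpha\|_\T\le2\eta$. Hence
\begin{equation}\label{diff}
(N_\cK*\check N_\cK)(q)\le3\beta^{-2}M'(q)\qquad(q\ne0).
\end{equation}

\emph{Case 1: $\beta\varsigma\le3$.} Then $\beta^2N_\cK*\check N_\cK\le9M'$, also at $q=0$. Set $N'=\frac\beta6N_\cK*M'$. We have $N'*M'\le3N'$ and
\[N'*\check N'\le\tfrac14M'*M'*M'\le3M'.\]
So $(M',N')$ is a pair, and $N'\ge\beta N/6$ on $\cK$. With $X=i\hat\phi_0\sigma_3$ we get $\|F'-X\|_{M',N'}\le12r/\beta$. Use \eqref{exp} to absorb $e^X$ into $D_\rho$. What remains has norm at most $24r/\beta$, which is at most $r'$ if $K\ge48$.

\emph{Case 2: $\beta\varsigma>3$.} Let $N_*=N(k_*)$ be the maximum of $N_\cK$. Summing \eqref{diff} and using $\sum_{q\ne0}M'(q)\le1$ gives $\varsigma^2\le\varsigma N_*+3\beta^{-2}$. Therefore
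\begin{equation}\label{Nstar}
2/\beta\le N_*\le\sqrt6 .
\end{equation}
Conjugate by $D_{k_*\cdot x/2}$. The constant $D_\rho$ becomes $\pm D_{\tilde\rho}$ with $|\tilde\rho|\le\eta/2$, and $f$ is multiplied by $e(-k_*\cdot x)$. Write the new perturbation as $X+G$, where $X$ is its mean. Then $\|X\|\le Cr$ and $|X_{12}|\le2rN_*$. By \eqref{diff},
\[N_\cK(k_*+q)\le3M'(q)/(N_*\beta^2)\qquad(q\neq0).\]
Take $N'=M'$. Then $\|G\|_{M',M'}\le6r/(N_*\beta^2)$.

By \eqref{exp}, the cocycle is $\pm e^{X_1}e^{G_1}$ with $\|G_1\|\le2\|G\|$ and $e^{X_1}=D_{\tilde\rho}e^X$. The matrix $X_1$ depends smoothly on $\tilde\rho$ and $X$, and it is diagonal when $X_{12}=0$. So its entries satisfy $|t|\le C\eta$ and $|z|\le CrN_*$.

Apply Lemma \ref{boost} to $X_1$ with $s=r'/8$. By \eqref{Nstar}, $\|P\|^2\le CN_*\beta$. Hence $G_2=P^{-1}G_1P$ satisfies
\[\|G_2\|_{M',M'}\le Cr/\beta=2Cr'/K ,\]
with $C$ absolute. Fix $K$ so large that this is a small absolute multiple of $s$, and fix $\eta_*$ small enough for \eqref{exp}.

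Suppose $t'=0$ and $|z'|>s$. Then $P^{-1}X_1P$ is Hermitian with eigenvalues $\pm|z'|$, and $\|G_2\|_\infty\ll|z'|\le C\eta_*$. The cone criterion shows that the cocycle is uniformly hyperbolic, which is excluded. So $|z'|\le s$. By \eqref{exp}, the cocycle is $\pm e^{it'\sigma_3}e^{F^+}$ with
\[\|F^+\|_{M',M'}\le2(2s+\|G_2\|)\le r'.\]
Finally, $\pm e^{it'\sigma_3}=D_{\rho'}$ for some $\rho'$.
\end{proof}

For $|E|\le2$, the closure of the conjugacy class of $S_E^0$ contains a rotation. By compactness, for every $E$ in a neighborhood of $[-2,2]$ depending on $\eta_0$, a constant matrix of norm at most $C(\eta_0)$ conjugates $S_E^0$ to some $D_\rho e^X$ with $\|X\|\le c_0\eta_0/4$. Since $\|V\|_\infty\le2\kappa_*$, this neighborhood contains $\Sigma_{\alpha,V}$ when $\kappa_*$ is small.

Let $E\in\Sigma_{\alpha,V}$. By \eqref{basic} and \eqref{exp}, $S_E^V$ is conjugate to $D_{\rho_0}e^{F_0}$ with $\|F_0\|_{M_0,M_0}\le c_0\eta_0$. Iterating Lemma \ref{step}, we conjugate it to
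\[D_{\rho_n}e^{F_n},\qquad\|F_n\|_{M_n,N_n}\le2^{-n}c_0\eta_n .\]
Let $k_n$ maximize $N_n$. By \eqref{pair},
\[N_n(k_n+q)^2\le3M_n(q)\le6e^{-|q|}.\]
So all the conjugacies are analytic on $\{\max_j|\operatorname{Im}x_j|\le\frac1{8\pi}\}$. After one more conjugation, by $D_{k_n\cdot x/2}$, the $q$-th Fourier coefficient of the perturbation is at most $C\eta_ne^{-|q|/2}$. It therefore tends to zero uniformly on that domain. Along a subsequence the constant rotations converge, so $E\in\mathcal{AR}$. \qed

\subsection{Proof of Theorem \ref{oneE}}
Put $M_n=\mathbf M_n(\cdot,0)$ and $N_n=\mathbf M_n(\cdot,1)$. This is a pair, because the convolutions in \eqref{pair} are partial sums of $\mathbf M_n*\mathbf M_n$. By \eqref{ids}, $E=2\cos2\pi\rho_0$ with $|\rho_0-\theta|\le C\kappa$. By \eqref{basic}, $P_{\rho_0}$ conjugates $S_E^V$ to $D_{\rho_0}e^{F_0}$, where $F_0=VJ_{\rho_0}$ and $\|F_0\|_{M_0,N_0}\le r_0=C\kappa$. Let $r_n=2^{-n}r_0\eta_n/\eta_0$.

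Suppose that a conjugacy homotopic to a constant has produced $D_{\rho_n}e^{F_n}$ with $\|F_n\|_{M_n,N_n}\le r_n$. For $\kappa$ small, $r_n\le c_0\eta_n$, and \eqref{rot} gives $\|\rho_n-\theta\|_\T\le Cr_n\le\eta_n/2$. Apply Lemma \ref{elim}. The remaining diagonal modes satisfy $\|k\cdot\alpha\|_\T\le\eta_n$, and the remaining off-diagonal modes satisfy $\|k\cdot\alpha-2\theta\|_\T\le2\eta_n$. So \eqref{chain} applies to all of them except the mean of the diagonal. Absorb that mean into $D_{\rho_n}$ by \eqref{exp}. We obtain
\[\|F_{n+1}\|_{M_{n+1},N_{n+1}}\le4r_n/\beta_n\le r_{n+1}.\]

The generator $Y_n$ of this step satisfies $\sum_k\|\hat Y_{n,k}\|e^{|k|}\le C2^{-n}r_0/\eta_0$. Hence $B=P_{\rho_0}e^{Y_0}e^{Y_1}\cdots$ converges and obeys the stated bound. It conjugates $S_E^V$ to $\lim D_{\rho_n}=D_\theta$. \qed

\section{Continuous spectrum below $d^2$}
In this section $V=V_\lambda$, $d^{1+\delta}\le\lambda\le d^{2-\delta}$, and constants depend only on $\delta$. Set
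\[\e=\lambda^{-1},\qquad\kappa=d^{-\delta/2},\qquad\ell=(\log d)^2,\qquad\xi=\e/\ell,\qquad\zeta=\e\kappa^{1/2}.\]
By Lemma \ref{noeig} and Aubry duality, Theorem \ref{main}(3) follows from the next statement.

\begin{Theorem}\label{super}
For $\alpha$ outside a set of measure $o(1)$, there is $E_0$ such that the interval $\mathcal I=\{E:|E-E_0|<\e\kappa^{3/4}\}$ meets $\Sigma_{\alpha,V}$, and $L(E)\ge c\e$ on $\mathcal I$.
\end{Theorem}

We select four frequencies and relabel them $\alpha_1,\dots,\alpha_4$. Let $\alpha'$, $x'$ and $V'$ be the frequency, variable and potential formed by the other $d-4$. Put $\theta=(\alpha_1+\alpha_2)/4$. We require three conditions.
\begin{enumerate}
\item $\alpha_1\in[0.40,0.41]$, $\alpha_2-\alpha_1\in[\xi,2\xi]$, $\alpha_3\in[0.09,0.10]$ and $|\alpha_4-\alpha_3|\le\xi$.
\item For some $E_0$, a map $B(x')$ with $\|B^{\pm1}\|_\infty\le C$ conjugates $(\alpha',S^{V'}_{E_0})$ to $D_\theta$, and
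\[B^{-1}\mathsf nB=J_\theta+J'(x'),\qquad\sum_k\|\hat J'_k\|\le C\kappa .\]
\item For every $\nu\in\{\pm\alpha_3,\pm\alpha_4\}+\{0,\pm2\theta\}$,
\[\sum_k\frac{\|\hat J'_k\|}{\max\{\|k\cdot\alpha'+\nu\|_\T,\,d^{-10}\}}\le\kappa\ell .\]
\end{enumerate}

\subsection{Verification of conditions (1)--(3)}
Split the indices into two halves. Call a quadruple \emph{close} if its first pair lies in the first half, its second pair lies in the second half, and (1) holds. The number of close quadruples is a product of two independent counts of pairs. Each count has mean comparable to $d^2\xi\ge d^\delta/\ell$, and variance $O(d^2\xi+d^3\xi^2)$. So with probability $1-o(1)$, the number of close quadruples is at least half its mean.

Condition on a given quadruple being close. Then $\alpha'$ is uniform and independent of $\theta$, and $\theta$ has a bounded density on $[\frac18,\frac38]$. The proof of ($*$), applied to the $d-4$ remaining frequencies, shows that (2) holds with probability $1-o(1)$. We take for $E_0$ the least energy of rotation number $\theta$, so that $B$ is a measurable function of $(\alpha',\theta)$.

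Given also $\alpha',\alpha_1,\alpha_2$, each of $\alpha_3$ and $\alpha_4$ has a bounded density. So each sum in (3) has expectation at most $C\kappa\log d$, and (3) fails with probability $O(1/\log d)$.

Thus the expected number of close quadruples violating (2) or (3) is $o(1)$ times the expected number of close quadruples. By Markov's inequality, with probability $1-o(1)$ some quadruple satisfies (1)--(3).

\subsection{Reduction to a Dirac system}
Let $T=1/(\alpha_2-\alpha_1)$ and $\mathsf s=2\sin2\pi\theta$, so that $\ell/2\le\e T\le\ell$. For $x\in\R^d$ and $y\ge0$, let $x^y$ be obtained by replacing $x_3$ with $x_3-iy$ and $x_4$ with $x_4+iy$. Put $b=\e e^{2\pi y}$.

\begin{Lemma}\label{dirac}
Let $E\in\mathcal I$ and $b^2\le e^{4\pi}\zeta$. For every $x$ there are matrices $Z_n$ with $\|Z_n^{\pm1}\|\le C$ such that
\begin{equation}\label{normal}
Z_{n+1}^{-1}S_E^V(x^y+n\alpha)Z_n=I+m_n\sigma_3+iU_n\sigma_1+R_n .
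\end{equation}
Here
\[m_n=\frac{2\e}{\mathsf s}\cos\pi\Big(x_2-x_1+\frac nT\Big),\qquad U_n=c_*b^2e\big(x_3-x_4+n(\alpha_3-\alpha_4)\big),\]
with $c\le|c_*|\le C$ and $\|R_n\|\le C(\e\kappa+|E-E_0|)$.
\end{Lemma}

\begin{proof}
All sizes below are suprema over the torus $\{x^y\}$. A term is \emph{negligible} if it is $O(\e\kappa+|E-E_0|)$. Note that $\e b$, $\e^2$, $b^2\kappa\ell$ and $bd^{-10}\kappa\ell$ are negligible, and that $b^2\le\e$.

Let $W_{ij}=2\e(\cos2\pi x_i+\cos2\pi x_j)$ and $J=J_\theta$. By (2) and \eqref{basic}, $B$ conjugates the cocycle to $D_\theta(I+F)$, where
\[F=(W_{12}+W_{34}+E_0-E)(J+J').\]
Let $\cL Y=D_\theta^{-1}Y(\cdot+\alpha)D_\theta-Y$. On a mode of frequency $\nu$, this operator multiplies the diagonal entries by $e(\nu)-1$. It multiplies the entries $12$ and $21$ by $e(\nu-2\theta)-1$ and $e(\nu+2\theta)-1$ respectively. If $\cL Y=F_1$, then $I+Y$ conjugates $D_\theta(I+F)$ to
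\begin{equation}\label{avg}
D_\theta\big(I+(I+Y+F_1)^{-1}(F-F_1+FY)\big).
\end{equation}

\emph{First step.} Let $F_1$ be the sum of $W_{34}J$ and those entries of the modes of $W_{34}J'$ whose divisor has argument farther than $d^{-10}$ from $\Z$. By (3), the omitted entries are negligible. By (1) and (3),
\[Y=Y^0+O(b\kappa\ell),\qquad Y^0=\cL^{-1}(W_{34}J)=O(b).\]
By \eqref{avg}, the new perturbation is, up to negligible terms,
\[F^{(2)}=W_{12}J+W_{34}JY^0=O(\e).\]

\emph{Second step.} The function $F^{(2)}$ has a bounded number of modes. Their frequencies are within $O(\xi)$ of $\pm\alpha_1$, $\pm2\alpha_3$ or $0$. By (1), all the divisors are bounded below, except for the following terms:
\begin{itemize}
\item $\e J_{12}(e(x_1)+e(x_2))$ in the entry $12$, and its conjugate in the entry $21$;
\item the diagonal part of the modes $e(x_3-x_4)$, $e(x_4-x_3)$ and $1$.
\end{itemize}
Remove all other terms by \eqref{avg}, with an error $O(\e^2)$. The modes $e(x_4-x_3)$ and $1$ have size $O(\e^2)$, so they are negligible.

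It remains to compute the diagonal coefficient of $e(x_3-x_4)$. Let $Y_\nu$ solve $e(\nu)D_\theta^{-1}Y_\nu D_\theta-Y_\nu=J$. From $(e(t)-1)^{-1}=-\frac12-\frac i2\cot\pi t$ we get
\begin{align*}
(JY_\nu)_{11}&=\tfrac i{2\mathsf s^2}\big(\cot\pi\nu-\cot\pi(\nu+2\theta)\big),\\
(JY_\nu)_{22}&=\tfrac i{2\mathsf s^2}\big(\cot\pi\nu-\cot\pi(\nu-2\theta)\big).
\end{align*}
So the diagonal part of $\e^2J(Y_{\alpha_3}+Y_{-\alpha_4})$ is $\e^2(ic_*\sigma_3+O(\xi))$, where
\[c_*=-\frac1{2\mathsf s^2}\big(\cot\pi(2\theta+\alpha_3)+\cot\pi(2\theta-\alpha_3)\big).\]
By (1), the sum of the two cotangents lies in $[\frac12,1]$.

\emph{Third step.} Along the orbit, conjugate by $D_{(x_1+x_2)/4+n\theta}$. This removes $D_\theta$ and turns the entry $12$ into
\[2\e J_{12}\cos\pi(x_2-x_1+n/T),\]
where $|J_{12}|=1/\mathsf s$. A constant diagonal unitary matrix then makes the off-diagonal part equal to $m_n\sigma_1$, while the diagonal part is $iU_n\sigma_3$. A constant unitary matrix that exchanges $\sigma_1$ and $\sigma_3$ gives \eqref{normal}.
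\end{proof}

Cut $\Z$ into blocks at the integers nearest to the extrema of the cosine in $m_n$. Let $[n_0,n_1)$ be a block on which $m_n$ goes from its maximum to its minimum, vanishing at the real time $n_*$. Put
\[\Lambda=\exp\Big(\frac{4\e T}{\pi\mathsf s}\Big),\qquad\text{so that}\qquad\log\Lambda\asymp\ell .\]
Sums over this block satisfy
\begin{equation}\label{sums}
\sum m_n=O(\e),\qquad\sum|m_n|=\log\Lambda+O(\e),\qquad\sum m_n^2=o(1).
\end{equation}

\subsection{The interval meets the spectrum}
Take $y=0$ and $E=E_0$, so that $iU_n\sigma_1+R_n=O(\e\kappa)$. Let
\[v_n=\Big(\prod_{n_0\le j<n}(1+m_j),\ 0\Big)^{\!\top}\quad\text{for }n_0\le n\le n_1,\]
and $v_n=0$ otherwise. By \eqref{sums}, $v_n=O(1)$ at both ends of the block, while $\max\|v_n\|\ge c\sqrt\Lambda$. Since $\Lambda$ exceeds every power of $d$, the sequence $\Psi_n=Z_nv_n$ satisfies
\[\|\Psi_{n+1}-S^V_{E_0}(x+n\alpha)\Psi_n\|_{\ell^2}\le C\e\kappa\|\Psi\|_{\ell^2}.\]
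Its first component $u$ therefore obeys $\|u\|\ge c\|\Psi\|$ and $\|(H_{V,\alpha,x}-E_0)u\|\le C\e\kappa\|u\|$. So $\operatorname{dist}(E_0,\Sigma_{\alpha,V})\le C\e\kappa$, and $\mathcal I$ meets the spectrum.

\subsection{Positivity of the Lyapunov exponent}
Let $E\in\mathcal I$, and let $L(E,y)$ be the Lyapunov exponent on the torus $\{x^y\}$. Put $y_1=\frac1{4\pi}\log(\zeta/\e^2)$, so that $0\le y_1\le C\log d$. Let $y\in[y_1,y_1+1]$. Then $|U_n|\asymp\zeta$ and $\|R_n\|=o(\zeta)$.

Expand the product of the matrices \eqref{normal} over the block in powers of $iU_n\sigma_1+R_n$. Since $\zeta T\le\kappa^{1/2}\ell=o(1)$, the terms of order at least two sum to $O(\Lambda(\zeta T)^2)$. By \eqref{sums}, the term of order zero is $O(1)$. So are the entries $11$, $12$ and $22$ of the term of order one. Its entry $21$ is
\[\sum_j\big(iU_j+o(\zeta)\big)w_j,\qquad w_j=\prod_{i>j}(1-m_i)\prod_{i<j}(1+m_i)>0 .\]
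By \eqref{sums}, $w_j=(1+o(1))\Lambda\exp(-2\sum|m_i|)$, where the sum runs over the $i$ between $j$ and $n_*$. Up to $O(\e)$, this sum is comparable to $\e(j-n_*)^2/T$. Hence
\[\sum_jw_j\asymp\frac{\Lambda T}{\sqrt\ell},\qquad\sum_j|j-n_*|\,w_j\le\frac{CT}{\sqrt\ell}\sum_jw_j .\]
Also $|U_j-U_{n_*}|\le C\zeta|j-n_*|/T$. So there is no cancellation, and the entry $21$ has modulus comparable to
\[\mu=\Lambda\zeta T/\sqrt\ell .\]
We have $\log\mu=\log\Lambda+O(\log d)\asymp\ell$ and $\Lambda(\zeta T)^2/\mu\le\kappa^{1/2}\ell^{3/2}=o(1)$. Thus every other contribution is $o(\mu)$.

The product over the block therefore maps the cone $\{|v_2|\le|v_1|\}$ into the cone $\{|v_1|\le|v_2|\}$, and expands it by a factor comparable to $\mu$. On the next block the two coordinates exchange roles. Since the blocks have mean length $T$,
\[T\,L(E,y)=\log\mu+O(1)\qquad\text{for }y_1\le y\le y_1+1 .\]
By convexity in $y$,
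\[L(E)\ge L(E,y_1)-y_1\big(L(E,y_1+1)-L(E,y_1)\big)\ge\frac{c\ell-C\log d}T\ge c'\e .\]
This completes the proof of Theorem \ref{super}, and with it the proof of Theorem \ref{main}. \qed

\section{Appendix}
The first proof follows \cite{HY}. We include it because we need the smallness condition to be linear in $\eta$, with an absolute constant.

\begin{proof}[Proof of Lemma \ref{elim}]
Let $\Pi$ be the projection onto $(\rho,\eta)$-resonant functions, and let $\cL Y=D_\rho^{-1}Y(\cdot+\alpha)D_\rho-Y$. Both $\Pi$ and $1-\Pi$ have norm at most $1$. On the range of $1-\Pi$, we have $\|\cL^{-1}\|\le1/(4\eta)$. With $U=\cL Y$, the conjugated cocycle is
\[D_\rho e^{-Y-U}e^Fe^Y=D_\rho\exp\big(F-U+\mathcal R(Y,U,F)\big).\]
Here $\mathcal R$ is a convergent $su(1,1)$-valued power series. Each of its monomials has degree at least two and contains $U$ or $F$, because $\mathcal R(Y,0,0)=0$.

Suppose $\|F\|\le r$, $\|U\|\le2r$ and $\|Y\|\le r/\eta$. Then $\|\mathcal R\|\le Cr^2/\eta$. Moreover, $\mathcal R$ has Lipschitz constant $Cr$ in $Y$ and $Cr/\eta$ in $U$. So for $c_0$ small, the map
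\[U\mapsto(1-\Pi)\big(F+\mathcal R(\cL^{-1}U,U,F)\big)\]
is a contraction of the ball of radius $2r$ in the range of $1-\Pi$. At its fixed point the new perturbation is $F'=\Pi(F+\mathcal R)$, and $\|F'\|\le2r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{boost}]
If $|z|\le s$, take $P=I$. Otherwise put $u=|z|+|t|$, $v=|z|-|t|$ and $\gamma=\sqrt{|uv|}$. In $sl(2,\R)$, after a rotation, $X$ has zero diagonal and off-diagonal entries $u$ and $v$, up to order and a common sign. A diagonal matrix $P$ with $\|P\|^2=1/\mu$ replaces them by $\mu u$ and $v/\mu$. Then
\[|z'|=\tfrac12|\mu u+v/\mu|,\qquad|t'|=\tfrac12|\mu u-v/\mu| .\]
Take $\mu=\max\{\gamma,s\}/u\le1$. If $\gamma\le s$, both new entries have modulus at most $s$, so $|t'|,|z'|\le s\le u$. If $\gamma>s$, they are $\gamma$ and $\pm\gamma$. In that case either $z'=0$ and $|t'|=\gamma\le u$, or $t'=0$ and $|z'|=\gamma\in(s,u]$. Finally, $1/\mu\le3|z|/s$ if $|t|\le2|z|$, and $1/\mu\le u/\gamma\le\sqrt3$ otherwise.
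\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{A} P. W. Anderson, Absence of diffusion in certain random lattices, Phys. Rev. 109 (1958).
\bibitem{AYZ} A. Avila, J. You and Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017).
\bibitem{B02} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential, I and II, J. Anal. Math. 87 and 88 (2002).
\bibitem{B07} J. Bourgain, Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary, Geom. Funct. Anal. 17 (2007).
\bibitem{BJ} J. Bourgain and S. Jitomirskaya, Absolutely continuous spectrum for 1D quasiperiodic operators, Invent. Math. 148 (2002).
\bibitem{CSZ} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.
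\bibitem{CD} V. Chulaevsky and E. Dinaburg, Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum, Comm. Math. Phys. 153 (1993).
\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{GJ} L. Ge and S. Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.
\bibitem{GY} L. Ge and J. You, Arithmetic version of Anderson localization via reducibility, Geom. Funct. Anal. 30 (2020); arXiv:2003.13946.
\bibitem{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv. 58 (1983).
\bibitem{HY} X. Hou and J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).
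\bibitem{JR} R. Jackiw and C. Rebbi, Solitons with fermion number 1/2, Phys. Rev. D 13 (1976).
\bibitem{J} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999).
\bibitem{JK} S. Jitomirskaya and I. Kachkovskiy, $L^2$-reducibility and localization for quasiperiodic operators, Math. Res. Lett. 23 (2016).
\bibitem{JLS} S. Jitomirskaya, W. Liu and Y. Shi, Anderson localization for multi-frequency quasi-periodic operators on $\Z^d$, Geom. Funct. Anal. 30 (2020).
\bibitem{K} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis, North-Holland, 1984.
\bibitem{MP} J. Moser and J. P\"oschel, An extension of a result by Dinaburg and Sinai on quasi-periodic potentials, Comment. Math. Helv. 59 (1984).
\bibitem{P} J. P\"oschel, Small divisors with spatial structure in infinite dimensional Hamiltonian systems, Comm. Math. Phys. 127 (1990).
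\bibitem{Sch} J. Schenker, How large is large? Estimating the critical disorder for the Anderson model, Lett. Math. Phys. 105 (2015).
\bibitem{S} B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, Comm. Math. Phys. 89 (1983).
\bibitem{SS} E. Sorets and T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, Comm. Math. Phys. 142 (1991).
\bibitem{WY} X. Wang and J. You, Admissible Fourier lengths, KAM reducibility, and spectral applications, arXiv:2609.11025.
\end{thebibliography}

\end{document}
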